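\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{tikz-cd}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathscr{A}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\Gpd}{\mathsf{Gpd}_\infty}
\newcommand{\Set}{\mathsf{Set}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\hAut}{\operatorname{hAut}}
\newcommand{\el}{\operatorname{el}}
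\newcommand{\sd}{\operatorname{sd}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\w}{\mathrm{w}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{Mapping spaces of manifolds from discrete monoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55P10, 55R35 (primary); 18N55, 57R32 (secondary)}

\begin{abstract}
We prove that the simplicial localization of any full category of compact manifolds at the homotopy equivalences recovers their mapping spaces. We also show that the discrete monoid of self-homotopy equivalences of a compact manifold $M$ has classifying space $B\hAut(M)$.
\end{abstract}
\maketitle

\section*{Introduction}

By a theorem of Mather and Thurston \cite{mather,thurston} (see also \cite{mcduff:homology}), the homology of the classifying space of the homeomorphism group of a compact manifold $M$ does not change when the group is made discrete. Its homotopy type does change, and for diffeomorphisms so does its homology. The same comparison can be made for the monoid $\hAut(M)$ of self-homotopy equivalences, which governs fibrations with fiber $M$. Writing $\delta$ for the discrete topology, one asks how far
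\[ B\hAut(M)^\delta \longrightarrow B\hAut(M) \]
is from being an equivalence. This is part of a broader problem: does the ordinary category of closed manifolds, with its homotopy equivalences inverted, remember the spaces of maps between them?

Positive results of this kind are known for larger categories. Dwyer and Kan \cite{dk:function,dk:classification} showed that $B\hAut(M)$ is the nerve of the category of \emph{all} spaces weakly equivalent to $M$. Their description of the localization, like the later ones by means of frames \cite{szumilo,kapulkin-szumilo}, uses resolutions such as $M\times\Delta^\bullet$. These do not exist in a category of closed manifolds, let alone in a monoid. It is also known that discrete monoids can have arbitrary connected classifying spaces \cite{mcduff:monoids}. The closest geometric computations are Segal's, for the discrete monoid of self-embeddings of $\R^n$ \cite{segal}, and Connes's, for the category of monotone degree one maps between finitely marked circles \cite{connes}. We know of no earlier answer to either question above for closed manifolds in general.

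We answer both. The map $B\hAut(M)^\delta\to B\hAut(M)$ is a weak homotopy equivalence, with no plus construction, and this remains true if only smooth maps are allowed on the left. More generally, localizing any full category of finitely dominated manifolds or polyhedra produces the correct mapping spaces. Very little has to be inverted: for a closed connected manifold $M$, the topological monoid of all self-maps of $M$ is obtained from the discrete one by inverting a \emph{single} element, namely a map that collapses one ball to a point.

The proof rests on the fact that the functors corepresented by $M\times\Delta^\bullet$ behave like a frame, although these objects lie outside the category. To show this we break a homotopy into small moves, following Thurston's idea of fragmentation \cite{thurston} (see \cite{nariman} for a modern account). Two maps differing by a small move become equal once a ball in the target is collapsed. Such collapses cannot be chosen naturally on the whole category, but they can be chosen naturally on any finite diagram, and that turns out to be enough.

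Section~\ref{sec:background} fixes the terminology, states the main theorem and derives its corollaries. Section~\ref{sec:approx} collects some consequences of simplicial approximation. In Section~\ref{sec:collapse} we collapse finite diagrams, and in Section~\ref{sec:frag} we fragment families of maps. Section~\ref{sec:proof} combines these to prove the main theorem, together with a version for compactly supported maps of arbitrary manifolds.

\section{Background and statement of the main theorem}\label{sec:background}

We first introduce the geometric notions (Section~\ref{sec:conical}) and the categorical ones (Section~\ref{sec:loc}). The results are stated in Section~\ref{sec:statement}.

\subsection{Conical spaces and collapses}\label{sec:conical}

We treat two settings at once. In the \textbf{continuous setting}, a space is a locally compact separable metrizable space and a map is a continuous map. In the \textbf{smooth setting}, a space is a second countable smooth manifold, possibly with corners, and a map is a smooth map. In either case $\Hom(K,N)$ is the set of maps from $K$ to $N$.

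A \textbf{family} of maps $K\to N$ over a simplex $Z$ is a map $H\colon K\times Z\to N$, and its \textbf{members} are the maps $H(-,z)$. It is \textbf{compactly supported} if there is a compact set $C\subseteq K$ such that $H(x,z)$ is independent of $z$ for $x\notin C$. Two maps are \textbf{compactly homotopic} if they are the ends of a compactly supported family over $\Delta^1$. Any two members of a compactly supported family are compactly homotopic, as one sees by restricting to a segment.

In both settings, the unqualified word ``homotopic'' refers to continuous homotopies with no condition on supports. We write $\Map(K,N)$ for the simplicial set whose $n$-simplices are the continuous maps $K\times\Delta^n\to N$.

\begin{definition}
A \textbf{collapse} of a space $N$ is a map $c\colon N\to N$, compactly homotopic to the identity, that sends some compact set $A\subseteq N$ to a point $a$ and restricts to an isomorphism $N\setminus A\to N\setminus\{a\}$. We say that $c$ \textbf{collapses} $A$.

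A set $W$ of maps has \textbf{enough collapses} of $N$ if, for every $x\in N$ and every neighborhood $U$ of $x$, some collapse in $W$ collapses a set $A\subseteq U$ with $x\in\inte A$.
\end{definition}

\begin{definition}
In the continuous setting, a space is \textbf{conical} if every point has an open neighborhood homeomorphic to the open cone on a compact space, with that point as the vertex. In the smooth setting, a space is \textbf{conical} if it is a manifold without boundary.
\end{definition}

Topological manifolds, with or without boundary, are conical, and so are countable locally finite polyhedra.

\begin{example}\label{ex:radial}
Let $x$ be a point of a conical space $N$. Write the points of a cone neighborhood of $x$ as $(l,s)$, where $s\in[0,\infty)$ is the radial coordinate. In the smooth setting, use polar coordinates in a chart $\R^n$ centered at $x$. Given $\varepsilon>0$, choose a smooth function $\varphi$ that vanishes on $[0,\varepsilon]$, has positive derivative on $(\varepsilon,\infty)$, and satisfies $\varphi(s)=s$ for $s\geq2\varepsilon$.

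The map $(l,s)\mapsto(l,\varphi(s))$, extended by the identity, is a collapse of the set $\{s\leq\varepsilon\}$. A compactly supported homotopy to the identity is given by $(l,(1-t)\varphi(s)+ts)$. We call such a collapse \textbf{radial}. Letting $x$ and $\varepsilon$ vary, we obtain enough collapses of $N$.
\end{example}

\subsection{Simplicial localization}\label{sec:loc}

We use \cite{lurie} and \cite{cisinski} as references for $\infty$-categories, and denote the $\infty$-category of $\infty$-groupoids by $\Gpd$. Sets and simplicial sets are regarded as $\infty$-groupoids. Categories and simplicial categories are regarded as $\infty$-categories, and a monoid is a category with one object.

Let $\C$ be an essentially small category and $W$ a set of its morphisms. We write $\lambda\colon\C\to\C[W^{-1}]$ for the localization in the sense of $\infty$-categories. The \textbf{saturation} of $W$ is the set of all morphisms inverted by $\lambda$. It contains the isomorphisms, has the 2-out-of-3 property, and gives the same localization as $W$. We call $W$ \textbf{saturated} if it equals its saturation.

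Restriction along $\lambda$ identifies $\Fun(\C[W^{-1}],\Gpd)$ with the full subcategory of $\Fun(\C,\Gpd)$ spanned by the functors that invert $W$. It has a left adjoint $\lambda_!$.

\begin{definition}
A morphism $u\colon E\to E'$ in $\Fun(\C,\Gpd)$ is a \textbf{$W$-equivalence} if $\lambda_!u$ is an equivalence. Equivalently, $u$ induces an equivalence on spaces of natural transformations into every functor that inverts $W$.
\end{definition}

The $W$-equivalences have the 2-out-of-3 property and are closed under colimits. A $W$-equivalence between functors that invert $W$ is an equivalence.

\begin{lemma}\label{lem:yoneda}
Let $\C\to\C'$ be a functor to a simplicial category that is the identity on objects and inverts $W$. Suppose that $\C(M,-)\to\C'(M,-)$ is a $W$-equivalence of functors on $\C$ for every object $M$. Then $\C[W^{-1}]\to\C'$ is an equivalence.
\end{lemma}

\begin{proof}
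The given transformation factors as
\[ \C(M,-)\longrightarrow\C[W^{-1}](\lambda M,\lambda-)\longrightarrow\C'(M,-). \]
Left Kan extension preserves corepresentable functors, so the first arrow is the unit of $\lambda_!\dashv\lambda^*$ and hence a $W$-equivalence. The second arrow is then a $W$-equivalence between functors that invert $W$, so it is an equivalence. Thus $\C[W^{-1}]\to\C'$ is fully faithful, and it is clearly essentially surjective.
\end{proof}

Let $\D$ be a category with a subcategory of weak equivalences containing all isomorphisms. Let $\w\D^{[n]}$ be the category of functors $[n]\to\D$ and natural weak equivalences. The nerves of these categories form Rezk's classification diagram \cite[Sec.~3.3]{rezk}. The complete Segal space associated to it presents the localization of $\D$ (see \cite[Thm.~3.8]{mazel-gee}, and also \cite{barwick-kan}). We need only the following consequence.

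\begin{theorem}\label{thm:rezk}
Let $\D_0\to\D$ be a functor preserving weak equivalences. If $\w\D_0^{[n]}\to\w\D^{[n]}$ induces a weak equivalence of nerves for every $n\geq0$, then $\D_0\to\D$ induces an equivalence of localizations.
\end{theorem}

For $E\colon\C\to\Set$, let $\el(E)$ be the category of pairs $(N,e)$ with $e\in E(N)$. Its weak equivalences are the morphisms that lie over $W$.

\begin{lemma}\label{lem:elements}
Let $W$ be saturated and let $u\colon E\to E'$ be a transformation of functors $\C\to\Set$. If $\el(E)\to\el(E')$ induces an equivalence of localizations, then $u$ is a $W$-equivalence.
\end{lemma}

\begin{proof}
The space of transformations $E\to F$ is the limit of the composite $\el(E)\to\C\xrightarrow{F}\Gpd$. If $F$ inverts $W$, this composite factors through the localization of $\el(E)$. The limit can be computed there, because restriction along a localization is fully faithful. The same applies to $E'$, so the two limits agree.
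\end{proof}

\subsection{Statement of the main theorem}\label{sec:statement}

Let $\C$ be a category whose objects are conical spaces and whose morphisms are some of the maps between them. We call $\C$ \textbf{homotopy-closed} if every map between its objects that is homotopic to a morphism of $\C$ is itself a morphism of $\C$. Full subcategories are examples, and so is the monoid of self-homotopy equivalences of a conical space.

Let $\C_\tp$ be the simplicial category with the same objects in which $\C_\tp(M,N)$ is the union of those components of $\Map(M,N)$ that contain a morphism of $\C$. Note that $\C_\tp$ is built from continuous maps in both settings.

\begin{theorem}\label{thm:main}
Let $\C$ be a homotopy-closed category of conical spaces, and let $W$ be a set of morphisms of $\C$ that become invertible in $\C_\tp$. Suppose that for every object $M$:
\begin{enumerate}
\item $W$ has enough collapses of $M$;
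\item either $M$ is compact, or $W$ contains a map $M\to M$ that is homotopic to the identity and has relatively compact image.
\end{enumerate}
Then the canonical functor $\C[W^{-1}]\to\C_\tp$ is an equivalence of $\infty$-categories.
\end{theorem}

The proof is given at the end of Section~\ref{sec:proof}. If $M$ is finitely dominated, then a map as in (2) exists: factor the identity up to homotopy through a finite complex, and in the smooth setting approximate the result by a smooth map. By Example~\ref{ex:radial}, the theorem therefore applies whenever the objects are finitely dominated and $W$ consists of the maps homotopic to an identity, or of all morphisms with a homotopy inverse in $\C$.

\begin{corollary}\label{cor:manifolds}
Let $\C$ be a full subcategory of compact topological manifolds and continuous maps, or of closed smooth manifolds and smooth maps. Let $W$ be its set of homotopy equivalences. Then $\C[W^{-1}]\to\Gpd$ is fully faithful.
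\end{corollary}

\begin{proof}
Manifolds have the homotopy type of CW complexes, and every continuous map of smooth manifolds is homotopic to a smooth one. Hence $\C_\tp$ is a full subcategory of $\Gpd$.
\end{proof}

\begin{corollary}\label{cor:monoid}
Let $G$ be a homotopy-closed monoid of self-maps of a finitely dominated conical space $M$. Then $BG\to BG_\tp$ is a weak equivalence. In particular,
\[ B\hAut(M)^\delta\longrightarrow B\hAut(M) \]
is a weak equivalence for every compact manifold or compact polyhedron $M$. If $M$ is a closed smooth manifold, $\hAut(M)^\delta$ may be replaced by its submonoid of smooth maps.
\end{corollary}

\begin{proof}
Let $W$ consist of the maps homotopic to the identity. The classifying space of an $\infty$-category is obtained by inverting all its morphisms. So $G$ has the same classifying space as $G[W^{-1}]\simeq G_\tp$.
\end{proof}

\begin{corollary}\label{cor:one}
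Let $M$ be a closed connected manifold, topological or smooth, and let $c$ be a radial collapse of a ball in a Euclidean chart of $M$. For every homotopy-closed monoid $G$ of self-maps of $M$ we have $G[c^{-1}]\simeq G_\tp$. In particular, $\Hom(M,M)[c^{-1}]\simeq\Map(M,M)$.
\end{corollary}

\begin{proof}
Let $A$ be the ball and let $W$ be the saturation of $\{c\}$. As $c$ becomes invertible in $G_\tp$, so does every element of $W$. If $g$ is an automorphism of $M$ isotopic to the identity, then $g$ and $g^{-1}$ lie in $G$. Hence $W$ contains $gcg^{-1}$, which collapses $g(A)$.

Given a neighborhood $U$ of a point $x$, we can choose $g$ with $x\in\inte g(A)$ and $g(A)\subseteq U$: shrink $A$ radially inside its chart, and then move its center to $x$. Thus $W$ has enough collapses.
\end{proof}

\begin{corollary}\label{cor:flat}
Let $M$ be a closed smooth manifold. Every fibration with fiber $M$ over a finite simplicial complex $B$ is equivalent to the homotopy colimit of a strictly commutative diagram of smooth homotopy equivalences $M\to M$, indexed by the poset of simplices of a subdivision of $B$.
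\end{corollary}

\begin{proof}
The fibration is classified by a map $B\to B\hAut(M)$ \cite{may}. By Corollary~\ref{cor:monoid}, this lifts up to homotopy to the nerve of the discrete monoid $G$ of smooth homotopy equivalences. By Lemma~\ref{lem:approx} below, the lift is represented by a simplicial map on an iterated barycentric subdivision of $B$. That map is a functor from a poset of simplices to $G$, and its homotopy colimit is classified by the original map.
\end{proof}

For instance, the Hopf fibration $S^3\to S^2$ arises from such a diagram of self-maps of the circle. It cannot arise from a diagram of homeomorphisms, since $S^2$ is simply connected.

\section{Simplicial approximation}\label{sec:approx}

An inclusion of simplicial sets $X_0\subseteq X$ is a weak equivalence if and only if, for all $k\geq0$, every map $(D^k,S^{k-1})\to(|X|,|X_0|)$ is homotopic through maps of pairs to a map into $|X_0|$. We will apply this criterion twice, each time with the help of the following form of simplicial approximation. It is a consequence of the properties of Kan's functor $\mathrm{Ex}^\infty$ \cite{kan}; see also \cite{jardine}.

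\begin{lemma}\label{lem:approx}
Let $(L,L_0)$ be a pair of finite simplicial complexes and $(X,X_0)$ a pair of simplicial sets. Every continuous map $(|L|,|L_0|)\to(|X|,|X_0|)$ is homotopic, through maps of pairs, to the realization of a simplicial map $(\sd^rL,\sd^rL_0)\to(X,X_0)$ for some $r\geq1$.
\end{lemma}

\begin{lemma}\label{lem:zigzag}
Let $\A_0$ be a full subcategory of $\A$. Suppose that every functor $D\colon P\to\A$ from a finite poset is connected to a functor with values in $\A_0$ by a finite zigzag of natural transformations, in which every term takes $p$ into $\A_0$ whenever $D(p)\in\A_0$. Then $\A_0\to\A$ induces a weak equivalence of nerves.
\end{lemma}

\begin{proof}
For $r\geq1$, the pair $(\sd^r\Delta^k,\sd^r\partial\Delta^k)$ is the nerve of a pair of finite posets $(P,P_0)$. By Lemma~\ref{lem:approx}, any map from $(D^k,S^{k-1})$ to the pair of classifying spaces is therefore represented by a functor $D\colon P\to\A$ with $D(P_0)\subseteq\A_0$. Since $\A_0$ is full, the zigzag restricts on $P_0$ to a zigzag in $\A_0$. It thus realizes to a homotopy of pairs that ends in the classifying space of $\A_0$.
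\end{proof}

The next fact is standard. We include a proof because our simplices are closed.

\begin{lemma}\label{lem:smoothing}
Let $K$ be a compact smooth manifold with corners and $N$ a smooth manifold without boundary. The smooth families form a simplicial subset $\Map^\infty(K,N)\subseteq\Map(K,N)$, and the inclusion is a weak equivalence.
\end{lemma}

\begin{proof}
The manifold $N$ is a smooth retract of an open subset of some $\R^d$. Weak equivalences are closed under retracts, so we may assume that $N$ is open in $\R^d$.

By Lemma~\ref{lem:approx}, it suffices to compress a simplicial map from a pair $(L,L_0)$ of finite ordered simplicial complexes. Such a map is a continuous map $a\colon K\times|L|\to N$ that is smooth on $K\times\sigma$ for each simplex $\sigma$ of $L_0$. Let $\varepsilon>0$ be less than the distance from the image of $a$ to the complement of $N$.

Choose an iterated barycentric subdivision $(L',L_0')$ that is sufficiently fine, and approximate $a(-,v)$ by a smooth map for each vertex $v$ of $L'$. Extending affinely over simplices gives a map $b\colon K\times|L'|\to\R^d$ within $\varepsilon$ of $a$. It is smooth on $K\times\sigma$ for every simplex $\sigma$ of $L'$.

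Let $\ell\colon L'\to L$ be the last vertex map, whose realization is homotopic to the identity as a map of pairs. Consider the homotopies
\[ a\bigl(x,(1-t)\ell(y)+ty\bigr)\qquad\text{and}\qquad(1-t)\,a(x,y)+t\,b(x,y). \]
They define simplicial maps $L'\times\Delta^1\to\Map(K,N)$ that send $L_0'\times\Delta^1$ into $\Map^\infty(K,N)$. Together they connect $a\ell$ to $b$, and $b$ lies in $\Map^\infty(K,N)$.
\end{proof}

\section{Collapsing finite diagrams}\label{sec:collapse}

In this section and the next, $\C$ is a category of spaces and maps, and $W$ is a set of its morphisms. We assume the following:
\begin{itemize}
\item[(H1)] a map that is compactly homotopic to a morphism of $\C$ is a morphism of $\C$;
\item[(H2)] $W$ is saturated and has enough collapses of every object.
\end{itemize}
The aim of this section is to collapse a neighborhood of a point in all terms of a finite diagram at once.

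\begin{proposition}\label{prop:collapse}
Let $Q$ be a finite poset and let $Q\to\C$ be a diagram with objects $N_q$ and morphisms $f_{qq'}\colon N_q\to N_{q'}$. Let $x_q\in N_q$ be points with $f_{qq'}(x_q)=x_{q'}$. Then there exist:
\begin{enumerate}
\item collapses $c_q\colon N_q\to N_q$ in $W$, collapsing sets $A_q$ with $x_q\in\inte A_q$;
\item a second diagram $Q\to\C$ with the same objects and with morphisms $\bar f_{qq'}$ satisfying $\bar f_{qq'}\,c_q=c_{q'}\,f_{qq'}$.
\end{enumerate}
Moreover, $\bar f_{qq'}$ lies in $W$ whenever $f_{qq'}$ does.
\end{proposition}

We first record when a map factors through a collapse.

\begin{lemma}\label{lem:descend}
Let $c\colon N\to N$ collapse $A$, and let $g\colon N\to N'$ be a map that is constant on a neighborhood of $A$. Then there is a unique map $\bar g\colon N\to N'$ with $\bar gc=g$, and it is compactly homotopic to $g$.
\end{lemma}

\begin{proof}
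The map $c$ is surjective. It is the identity outside a compact set, so it is proper and hence a quotient map. Its only fiber with possibly more than one point is $A=c^{-1}(a)$. Therefore $\bar g$ exists uniquely as a continuous map.

Away from $a$, the map $\bar g$ is the composite of $g$ with the inverse of an isomorphism. If $V\supseteq A$ is an open set on which $g$ is constant, then $V=c^{-1}(c(V))$. So $c(V)$ is an open neighborhood of $a$ on which $\bar g$ is constant. In the smooth setting these two facts show that $\bar g$ is smooth.

Finally, composing $\bar g$ with a compactly supported homotopy from the identity to $c$ gives a compactly supported homotopy from $\bar g$ to $g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:collapse}]
We choose the $c_q$ by descending induction on $Q$. Suppose that $c_{q'}$ has been chosen for all $q'>q$. The set
\[ U_q=\bigcap_{q'>q}f_{qq'}^{-1}(\inte A_{q'}) \]
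is an open neighborhood of $x_q$, because $Q$ is finite. (For maximal $q$ it is all of $N_q$.) By (H2), some $c_q\in W$ collapses a set $A_q\subseteq U_q$ with $x_q\in\inte A_q$.

For $q<q'$, the map $c_{q'}f_{qq'}$ is constant on the neighborhood $U_q$ of $A_q$. Lemma~\ref{lem:descend} gives a map $\bar f_{qq'}$ with $\bar f_{qq'}c_q=c_{q'}f_{qq'}$, and it is a morphism of $\C$ by (H1). Put $\bar f_{qq}=\id$. For $q\leq q'\leq q''$ we have
\[ \bar f_{q'q''}\,\bar f_{qq'}\,c_q=c_{q''}\,f_{qq''}=\bar f_{qq''}\,c_q. \]
Since $c_q$ is surjective, the maps $\bar f_{qq'}$ form a diagram. The last assertion follows from the 2-out-of-3 property of $W$.
\end{proof}

\section{Fragmentation of families}\label{sec:frag}

We keep the hypotheses (H1) and (H2). Let $K$ be any space, not necessarily an object of $\C$. Let $E$ be a subfunctor of $\Hom(K,-)\colon\C\to\Set$ that is closed under compact homotopy.

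Write $E_n(N)$ for the set of compactly supported families $K\times\Delta^n\to N$ whose members lie in $E(N)$. These sets form a simplicial set $E_\bullet(N)$, functorial in $N\in\C$. The constant families give an inclusion $E\subseteq E_n$. This section is devoted to the following result.

\begin{theorem}\label{thm:frame}
The inclusion $E\to E_\bullet$ is a $W$-equivalence.
\end{theorem}

The mechanism is easiest to see for a single target. Suppose that $g,g'\colon K\to N$ agree outside a set that both of them send into $A$. If $c$ collapses $A$, then $cg=cg'$, so $g$ and $g'$ are identified once $c$ is inverted. We will cut a family into finitely many moves of this kind, and use Proposition~\ref{prop:collapse} to make each move in a whole finite diagram of targets.

Fix $n$, and realize $Z=\Delta^n$ in the unit ball of $\R^n$ with one vertex at the origin. Choose a metric on $K$, and give $K\times Z$ the maximum of this metric and the Euclidean one.

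\begin{lemma}\label{lem:frag}
Let $C\subseteq K$ be compact and let $\varepsilon>0$. There are maps $\rho_0,\dots,\rho_m\colon K\times Z\to K\times Z$ and subsets $S_1,\dots,S_m\subseteq C\times Z$ of diameter less than $\varepsilon$ such that:
\begin{enumerate}
\item $\rho_j(x,z)=(x,\mu_j(x,z)\,z)$ for some function $\mu_j$ with values in $[0,1]$;
\item $\rho_0=\id$ and $\rho_m(x,z)=(x,0)$;
\item for $1\leq j\leq m$ and $y\in C\times Z$, the points $\rho_{j-1}(y)$ and $\rho_j(y)$ are either equal or both in $S_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $K\times Z$ by $(K\setminus C)\times Z$ together with finitely many open sets of diameter less than $\varepsilon/2$. Let $\alpha_1,\dots,\alpha_s$ be a subordinate partition of unity, smooth in the smooth setting. Each of the sets
\[ T_i=\{y\in C\times Z\mid\alpha_i(y)\neq0\} \]
has diameter less than $\varepsilon/2$. Choose an integer $R>4/\varepsilon$ and put $m=Rs$. For $0\leq l<R$ and $0\leq i\leq s$, define
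\[ \mu_{ls+i}=1-\frac{l+\alpha_1+\dots+\alpha_i}{R}. \]
This is unambiguous because the $\alpha_i$ sum to $1$. We have $\mu_0=1$ and $\mu_m=0$, which gives (1) and (2).

Let $j=ls+i$ with $1\leq i\leq s$, and put $S_j=\rho_{j-1}(T_i)\cup\rho_j(T_i)$. Since $\mu_{j-1}-\mu_j=\alpha_i/R$, condition (3) holds.

Both $\mu_{j-1}$ and $\mu_j$ are within $1/R$ of the constant $1-l/R$. Hence every point of $S_j$ is within $1/R$ of the image of $T_i$ under the map $(x,z)\mapsto(x,(1-l/R)z)$. That map does not increase distances. So the diameter of $S_j$ is less than $\varepsilon/2+2/R<\varepsilon$.
\end{proof}

Put $\D=\el(E_n)$. Let $\D_0=\el(E)$, which is the full subcategory of $\D$ spanned by the constant families.

\begin{proposition}\label{prop:zigzag}
Let $Q$ be a finite poset and $D\colon Q\to\D$ a functor. There is a zigzag of natural weak equivalences
\[ D=D_0\longrightarrow\bar D_1\longleftarrow D_1\longrightarrow\cdots\longrightarrow\bar D_m\longleftarrow D_m \]
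such that $D_m$ takes values in $\D_0$. Moreover, every functor in the zigzag has the following two properties:
\begin{enumerate}
\item it takes $q$ into $\D_0$ whenever $D$ does;
\item it takes $q\leq q'$ to a weak equivalence whenever $D$ does.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $D(q)=(N_q,H_q)$ with $H_q\colon K\times Z\to N_q$. Let $f_{qq'}$ be the underlying morphisms, so that $f_{qq'}H_q=H_{q'}$. As $Q$ is finite, there is a compact set $C\subseteq K$ such that $H_q(x,z)$ is independent of $z$ for all $q$ and all $x\notin C$. If $C$ is empty we take $m=0$, so assume that it is not.

For each $y\in C\times Z$, apply Proposition~\ref{prop:collapse} to the points $H_q(y)$. This gives collapses $c_q^y$ of sets $A_q^y$, and morphisms $\bar f^{\,y}_{qq'}$. The open sets
\[ V_y=\bigcap_{q\in Q}H_q^{-1}(\inte A^y_q) \]
cover the compact space $C\times Z$. Let $\varepsilon$ be a Lebesgue number of this cover, and let $\rho_j$ and $S_j$ be as in Lemma~\ref{lem:frag}.

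Define $D_j(q)=(N_q,H_q\rho_j)$, with the same morphisms $f_{qq'}$. The family $H_q\rho_j$ is independent of $z$ outside $C$, and its member at $z=0$ is $H_q(-,0)$. All its members therefore lie in $E(N_q)$, and $D_j$ is a functor to $\D$. We have $D_0=D$, and $D_m$ takes values in $\D_0$.

Now fix $j\geq1$ and choose $y$ with $S_j\subseteq V_y$. Write $c_q$, $A_q$ and $\bar f_{qq'}$ for the data attached to $y$. We claim that
\begin{equation}\label{eq:move}
c_q\,H_q\,\rho_{j-1}=c_q\,H_q\,\rho_j\qquad\text{for all }q\in Q.
\end{equation}
At a point outside $C\times Z$, the maps $H_q\rho_{j-1}$ and $H_q\rho_j$ already agree. At a point of $C\times Z$, the values of $\rho_{j-1}$ and $\rho_j$ are either equal or both in $S_j$. In the latter case $H_q$ sends both into $A_q$, on which $c_q$ is constant. This proves \eqref{eq:move}.

Define $\bar D_j(q)=(N_q,c_qH_q\rho_j)$, with morphisms $\bar f_{qq'}$. This is a functor to $\D$, since
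\[ \bar f_{qq'}\,c_q\,H_q\,\rho_j=c_{q'}\,f_{qq'}\,H_q\,\rho_j=c_{q'}\,H_{q'}\,\rho_j. \]
The maps $c_q$ form a natural weak equivalence $D_j\to\bar D_j$. By \eqref{eq:move}, they also form a natural weak equivalence $D_{j-1}\to\bar D_j$.

If $H_q$ is a constant family, then so are $H_q\rho_j$ and $c_qH_q\rho_j$, which gives (1). Property (2) is clear for $D_j$. For $\bar D_j$ it is the last assertion of Proposition~\ref{prop:collapse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frame}]
Fix $n$ as above, and let $k\geq0$. A functor from a finite poset $P$ to $\w\D^{[k]}$ is the same as a functor $P\times[k]\to\D$ that sends the morphisms in the direction of $P$ to weak equivalences.

Apply Proposition~\ref{prop:zigzag} with $Q=P\times[k]$. By property (2), the resulting zigzag consists of functors $P\to\w\D^{[k]}$ and natural transformations between them. By property (1), it meets the hypothesis of Lemma~\ref{lem:zigzag} for the full subcategory $\w\D_0^{[k]}$. Hence $\w\D_0^{[k]}\to\w\D^{[k]}$ induces a weak equivalence of nerves.

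By Theorem~\ref{thm:rezk}, the inclusion $\D_0\to\D$ induces an equivalence of localizations. By Lemma~\ref{lem:elements}, $E\to E_n$ is a $W$-equivalence.

In $\Fun(\C,\Gpd)$, the functor $E_\bullet$ is the colimit of the simplicial object $[n]\mapsto E_n$, and $E$ is the colimit of the constant simplicial object. Thus $E\to E_\bullet$ is a colimit of $W$-equivalences.
\end{proof}

\section{Localizations of categories of manifolds}\label{sec:proof}

We now deduce two results from Theorem~\ref{thm:frame}. The first concerns compactly supported maps, as in the theorem of Mather and Thurston, and needs no finiteness hypothesis.

\begin{theorem}\label{thm:compact-support}
Let $M$ be a conical space. Let $G$ be a monoid of self-maps of $M$, each equal to the identity outside a compact set, and suppose that $G$ is closed under compact homotopy. Let $G_\bullet$ be the simplicial monoid of compactly supported families with members in $G$.

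If $W$ is a set of collapses that has enough collapses of $M$, then $G[W^{-1}]\simeq G_\bullet$. In particular, $BG\to BG_\bullet$ is a weak equivalence.
\end{theorem}

\begin{proof}
All members of a family in $G_\bullet$ agree with the identity outside a common compact set, so $G_\bullet$ is closed under composition. Every collapse lies in $G$ and in the identity component of $G_\bullet$. Hence $G\to G_\bullet$ inverts $W$, and we may replace $W$ by its saturation.

Hypotheses (H1) and (H2) now hold for $\C=G$. Theorem~\ref{thm:frame}, with $K=M$ and $E=\C(M,-)$, verifies the hypothesis of Lemma~\ref{lem:yoneda}. This gives the first claim. The second follows by inverting all morphisms, since Example~\ref{ex:radial} provides a suitable $W$.
\end{proof}

The second is the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replacing $W$ by its saturation preserves the hypotheses, so we may assume that (H1) and (H2) hold. Fix an object $M$. By Lemma~\ref{lem:yoneda}, it suffices to show that
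\[ u\colon\C(M,-)\longrightarrow\C_\tp(M,-) \]
is a $W$-equivalence.

There is a map $r\colon M\to M$ in $W$ that is homotopic to the identity and has relatively compact image; for compact $M$ we take the identity. Choose a compact subspace $K\subseteq M$ containing the image of $r$. In the smooth setting, let $K$ be a submanifold of codimension zero, possibly with boundary. Then $r=id'$, where $i\colon K\to M$ is the inclusion and $d'\colon M\to K$ is a map.

Define
\[ E(N)=\{\,g\in\Hom(K,N)\mid gd'\in\C(M,N)\,\}. \]
This is a subfunctor of $\Hom(K,-)$, and it is closed under homotopy because $\C$ is homotopy-closed. Let $E_\tp(N)$ be the union of the components of $\Map(K,N)$ that meet $E(N)$.

Since $K$ is compact, every family of maps out of $K$ is compactly supported. In the continuous setting, therefore, $E_\bullet=E_\tp$. In the smooth setting, $E_\bullet(N)$ is the part of $\Map^\infty(K,N)$ lying over $E_\tp(N)$, so $E_\bullet\to E_\tp$ is an equivalence by Lemma~\ref{lem:smoothing}. In either case, Theorem~\ref{thm:frame} shows that $v\colon E\to E_\tp$ is a $W$-equivalence.

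Precomposition with $i$ and with $d'$ gives a commutative diagram of functors on $\C$:
\[
\begin{tikzcd}
\C(M,-)\arrow[r,"i^*"]\arrow[d,"u"'] & E\arrow[r,"d'^*"]\arrow[d,"v"] & \C(M,-)\arrow[d,"u"]\\
\C_\tp(M,-)\arrow[r,"i^*"] & E_\tp\arrow[r,"d'^*"] & \C_\tp(M,-).
\end{tikzcd}
\]
Both horizontal composites are precomposition with $r$. The lower one is an equivalence, because $r$ is homotopic to the identity. The functor $\lambda_!$ takes the upper one to precomposition with $\lambda r$ on the functor corepresented by $\lambda M$. This is an equivalence too, because $r\in W$.

It follows that $\lambda_!u$ is a retract of the equivalence $\lambda_!v$. Hence $\lambda_!u$ is an equivalence.
\end{proof}

\begin{remark}
Theorem~\ref{thm:frame} also recovers the homotopy type of $M$ from its set of points. Let $G$ be as in Corollary~\ref{cor:monoid} and take $K$ to be a point. A $W$-equivalence induces an equivalence on colimits, since constant functors invert $W$. The homotopy orbits of the discrete monoid $G$ acting on the discrete set underlying $M$ are therefore equivalent to the Borel construction for the action of $G_\tp$ on the space $M$.
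\end{remark}

\begin{remark}
Compactness enters through the Lebesgue number in Proposition~\ref{prop:zigzag}. We do not know whether Theorem~\ref{thm:main} holds for manifolds that are not finitely dominated, if no condition is placed on supports. The argument also says nothing about real analytic maps, among which there are no nontrivial collapses of balls.
\end{remark}

\end{document}
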